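\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\h}{\mathbf{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bk}{\backslash}

\title{Poissonian pair correlation in discrete lattice orbits\\ and on Veech surfaces}
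\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Burrin and Fairchild computed the mean value over $\SL_2(\R)/\G$ of a sum over pairs in two discrete orbits of a lattice $\G$, and deduced that the holonomy vectors of a Veech surface have Poissonian pair correlation on average. For pairs at bounded distance we remove the average, provided that the Lyapunov exponents of the nontrivial Galois conjugates of the nonarithmetic lattice $\G$ sum to less than one. In particular every Veech surface with quadratic trace field has Poissonian pair correlation. Hence in each genus, with at most finitely many exceptional Teichm\"uller curves and with none in genus two, the pair correlation is Poissonian if and only if the surface is nonarithmetic. The main ingredient is a square-root estimate for exponential sums over holonomy vectors, which holds on every nonarithmetic Veech surface.
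\end{abstract}

\section{Introduction}

Let $\G<G=\SL_2(\R)$ be a nonuniform lattice, and let $\Lambda\subset\R^2\setminus\{0\}$ be a discrete orbit of its linear action. At large scales $\Lambda$ is uniformly distributed with a density $c_\Lambda>0$ \cite{V89,V98,BNRW}. Much less is known at the scale of the mean distance between its points. The orbit $\SL_2(\mathbf Z)e_1$ lies in a lattice, but for nonarithmetic $\G$ there is no such constraint, and one may ask whether nearby points of $\Lambda$ are correlated at all.

The question is of particular interest for Veech surfaces, that is, translation surfaces $M$ whose Veech group $\G_M$ is a lattice. For these, finitely many discrete $\G_M$-orbits make up the set $S_M$ of holonomy vectors of saddle connections \cite{V89}. Wu \cite{Wu} showed that $S_M$ contains arbitrarily close pairs when $M$ is nonarithmetic, and Dozier \cite{Doz} found unit balls containing arbitrarily many holonomy vectors of the golden~L. Burrin and Fairchild \cite{BF} proved a mean value formula for pairs, which yields an upper bound for the number of close pairs on each surface, and an asymptotic on average over its linear images. Two other applications of their formula have since been sharpened: counting in generic Borel sets by Kelmer and Yu \cite{KY}, and counting pairs of bounded determinant by Gottlieb Fenves \cite{GF}. To our knowledge, the asymptotic number of close pairs was not known for any individual nonarithmetic Veech surface.

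Our main theorem is a pointwise form of the mean value formula for close pairs. It is stated in Section~\ref{sec:main}, after the results for Veech surfaces.

\subsection{Applications}

Let $M$ be a Veech surface and $c_M=\lim_{R\to\infty}\#(S_M\cap B_R)/|B_R|$. The trace field of $\G_M$ is totally real, and its degree $d$ is $1$ exactly when $M$ is arithmetic. To its $d$ embeddings correspond $d$ of the Lyapunov exponents of the Kontsevich--Zorich cocycle over the Teichm\"uller curve of $M$. We denote them by $\lambda_1=1$ and $\lambda_2,\dots,\lambda_d\in[0,1)$.

\subsubsection{Pair correlations}

Following \cite{BF}, set
\[
R_2(B_s,S_M,R)=\frac{\#\{(x,y)\in S_M\times S_M:\ |x|\le R,\ 0<|y-x|\le s/\sqrt{c_M}\}}{\#(S_M\cap B_R)}.
\]
The pair correlation is \emph{Poissonian} if this tends to $|B_s|=\pi s^2$ for all $s>0$. By \cite[Theorem 1.7]{BF} this holds after averaging over a cone of linear transformations.

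\begin{thm}\label{thm:pc}
Every Veech surface with quadratic trace field has Poissonian pair correlation. More generally, so does every nonarithmetic Veech surface with $\lambda_2+\dots+\lambda_d<1$. For such a surface and all bounded Jordan measurable sets $\Omega,B\subset\R^2$,
\[
\lim_{R\to\infty}\frac{\#\{(x,y)\in S_M\times S_M:\ x\in R\Omega,\ y-x\in B\setminus\{0\}\}}{R^2}=c_M^2|\Omega||B|.
\]
\end{thm}

Examples include the golden L, the regular octagon and decagon, and the double pentagon and heptagon. For these surfaces the upper bound $C\eta^2$ of \cite[Theorem 1.5]{BF} on the mean number of neighbors within distance $\eta$ becomes the exact limit $\pi c_M\eta^2$. On an arithmetic surface $S_M$ is uniformly discrete, so the pair correlation is not Poissonian. This leads to the following dichotomy, for surfaces without marked points.

\begin{coro}\label{cor}
In each genus $\geq2$, outside finitely many $\GL_2(\R)$-orbits, a Veech surface has Poissonian pair correlation if and only if it is nonarithmetic. There are no exceptions in genus two, nor in $\cH(4)$, $\cH(3,1)$, $\cH^{\rm odd}(2,2)$ and $\cH(2,1,1)$.
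\end{coro}

\subsubsection{Exponential sums}

The characters $\vartheta$ of the additive group generated by $S_M$ form a torus, which we equip with its Haar probability measure. The sum $E_R(\vartheta)=\sum_{x\in S_M\cap B_R}\vartheta(x)$ has mean square $\asymp R^2$. The next theorem says that almost all of this comes from characters with square-root cancellation. It needs no condition on the trace field or the exponents.

\begin{thm}\label{thm:flatM}
If $M$ is a nonarithmetic Veech surface, then for every $\eps>0$,
\[
\int_{\{|E_R|>R^{1+\eps}\}}|E_R(\vartheta)|^2\,d\vartheta=o(R^2).
\]
\end{thm}

This fails on every arithmetic surface, where $|E_R|\gg R^2$ on a set of measure $\gg R^{-2}$.

\subsection{A pointwise formula for pairs}\label{sec:main}

Assume $-I\in\G$. For discrete orbits $\Lambda_1,\Lambda_2$, let $\varphi(c)$ be the number of $\G$-classes of pairs $(x,y)\in\Lambda_1\times\Lambda_2$ with determinant $x\wedge y=c$. Let $x^*$ be the vector orthogonal to $x$ with $x\wedge x^*=1$. The main theorem of \cite{BF} states that if the orbits are scaled to have the standard density $c_\G$, and $f$ is bounded, semicontinuous and compactly supported, then
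\begin{multline}\label{MVF}
\int_{G/\G}\sum_{x\in\Lambda_1,\,y\in\Lambda_2}f(gx,gy)\,d\mu(g)=c_\G\sum_{c\ne0}\frac{\varphi(c)}{|c|}\int_\R\int_{\R^2}f(x,tx+cx^*)\,dx\,dt\\
+\delta_{\Lambda_1,\Lambda_2}c_\G\int_{\R^2}\big(f(x,x)+f(x,-x)\big)\,dx,
\end{multline}
where $\mu$ is the invariant probability measure. Other orbits are handled by rescaling. Pairs of bounded determinant fall into finitely many $\G$-classes and can be counted one class at a time. Close pairs in $B_R$ are spread over $\asymp R^2$ classes, each contributing $O(1)$ pairs on average, which is what makes the integral over $G/\G$ hard to remove.

We work under the following assumption.
\begin{itemize}
\item[(A)] $\G$ is a nonuniform lattice containing $-I$. It lies in $\SL_2(\K)$ for a totally real number field $\K\subset\R$ of degree $d\ge2$, and it preserves a finitely generated $\mathcal O_\K$-module $\cL\subset\K^2$ of rank two.
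\end{itemize}
Let $\sigma_1=\mathrm{id},\sigma_2,\dots,\sigma_d$ be the embeddings of $\K$. Let $\lambda_j\geq0$ be the Lyapunov exponent of $\sigma_j:\G\to G$ over the geodesic flow, normalized so that $\lambda_1=1$. Concretely, $\|\sigma_j\g\|=\|\g\|^{\lambda_j+o(1)}$ for most $\g$ in a large ball; see Lemma~\ref{lm:LLN}.

\begin{thm}\label{thm:main}
Assume {\rm(A)} and $\lambda_2+\dots+\lambda_d<1$. Let $\Lambda_1,\Lambda_2\subset\K^2$ be discrete $\G$-orbits. Then for \emph{every} $g\in G$ and every compactly supported Riemann integrable $f$ on $\R^2\times\R^2$,
\[
\lim_{R\to\infty}\frac1{R^2}\sum_{\substack{x\in g\Lambda_1,\ y\in g\Lambda_2\\ x\ne y}}f\Big(\frac xR,\,y-x\Big)=c_{\Lambda_1}c_{\Lambda_2}\iint_{\R^2\times\R^2}f(v,w)\,dv\,dw.
\]
\end{thm}

\begin{rmk}
We expect Theorem~\ref{thm:pc} to hold for all nonarithmetic Veech surfaces, but we do not prove this, and we obtain no rate of convergence. The condition on the sum of the exponents is used once, at the end of Section~\ref{sec:diff}. It ensures that the $\asymp Q^4$ differences of typical vectors of length $\le Q$ lie in a box of $\cL$ with far fewer than $Q^4$ points. The regular $14$-gon, with $\lambda_2+\lambda_3=1$, is just outside this range.
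\end{rmk}

\subsection{Discussion of proofs and structure of the paper}

By $\G$-invariance, pairs at distance $\asymp1$ in $B_R$ correspond to pairs at distance $\asymp Q$ in a ball of radius $\asymp Q$, where $Q=\sqrt R$, weighted by a rapidly oscillating function of their difference (Section~\ref{sec:proofs}). We evaluate the weighted sum by the circle method on the torus dual to $\cL$ (Section~\ref{sec:diff}). On the minor arcs the trivial estimate has exactly the size of the main term. It can only be attained if the exponential sum over the orbit concentrates on a set of polynomially small measure.

Such concentration is excluded in Section~\ref{sec:flat} by induction on scales. The sum at scale $LU$ is built from $\asymp L^2$ translates under $\G$ of sums at scale $U$. We show that these translates can only add up to much more than $L$ times their size at peaks that are isolated in the direction of $\sigma_1$. Section~\ref{sec:UP} uses a second embedding to show that functions with isolated peaks have almost no Fourier mass on the orbit. Sections~\ref{sec:defs}--\ref{sec:Galois} contain preliminaries.

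Several ideas come from elsewhere. Factoring a ball of $\G$ in order to run the circle method on an orbit follows Bourgain and Kontorovich \cite{BK}. Galois conjugates play a related role in the work of Avila and Delecroix on weak mixing \cite{AD}. Proposition~\ref{prop:UP} is a fractal uncertainty principle in the spirit of \cite{DZ}, proved by the kernel splitting of the Stein--Tomas restriction argument. The first step of Proposition~\ref{prop:step} uses the ``low lemma'' of the high--low method \cite{GSW,GMW}.

\section{Basic definitions}\label{sec:defs}

We assume (A) throughout. Replacing $\cL$ by $\frac1n\cL$, we may suppose that the orbits $\Lambda,\Lambda_1,\Lambda_2\subset\K^2$ under consideration lie in $\cL$.

\subsection{Notation}

We write $|x|$ for the Euclidean norm, $B_r$ for the closed disk of radius $r$ about $0$, $\|g\|$ for the operator norm, and $\G_L=\{\g\in\G:\|\g\|\le L\}$. The matrix with columns $x,y$ is $(x\,|\,y)$, and $g_x=(x\,|\,x^*)\in G$. In the coordinates $g=(x\,|\,x^*+tx)$, Haar measure is $dg=dx\,dt$. Implied constants may depend on $\G$, $\cL$, the orbits, fixed test functions, and fixed constants named $C$ or $C_1$.

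We set $e(t)=e^{2\pi it}$ and $\hat\psi(\xi)=\int\psi(x)e(-x\cdot\xi)\,dx$. Fix a smooth even function $\zeta$ with $\one_{B_1}\le\zeta\le\one_{B_2}$. A \emph{majorant of $B_r$} is an even Schwartz function $\psi\ge\one_{B_r}$ with $\hat\psi$ supported in $B_{1/r}$.

\subsection{Discrete orbits and cusps}

A discrete orbit meets each line through the origin in at most two points. For $a\in C_c(\R^2)$ and $r>0$ we have \cite{V98,BNRW}
\begin{equation}\label{equi}
\lim_{Q\to\infty}Q^{-2}\sum_{x\in\Lambda}a(x/Q)=c_\Lambda\int a,\qquad \#(\Lambda\cap B_r)\ll r^2.
\end{equation}
The nonzero determinants between two discrete orbits are bounded away from $0$, and by \cite[Section 7]{BF} we have, for all $r>0$,
\begin{equation}\label{phi}
\sum_{0<|c|\le r}\varphi(c)\ll r^2,\qquad\text{and hence}\qquad\sum_{0<|c|\le r}\frac{\varphi(c)}{|c|}\ll r.
\end{equation}

Let $Z$ be the union of the scaled orbits attached to the finitely many cusps \cite[Section 4]{BF}. The stabilizer of $z\in Z$ in $\G$ is generated by $x\mapsto x+(z\wedge x)z$. So for $c\neq0$ the set $\{x\in\Lambda:z\wedge x=c\}$ is a union of $\varphi(c)$ arithmetic progressions of step $cz$, where $\varphi$ refers to the orbits $\G z$ and $\Lambda$.

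Put $\ell(g)=\min_{z\in Z}|g^{-1}z|$, and note that $(v\,|\,w)^{-1}z=(z\wedge w,\,v\wedge z)$. The sets $\{\ell\ge\eps\}$ are compact in $\G\bk G$ and exhaust it. We fix nonnegative $\rho_\eps\in C_c(G)$ such that
\begin{equation}\label{rho}
\sum_{\g\in\G}\rho_\eps(\g g)\le1,\quad\text{with equality if }\ell(g)\ge\eps.
\end{equation}

\subsection{The dual torus}

Let $\T$ be the torus dual to $\cL$, with Haar probability measure, and let $e_x$ be the character of $\T$ given by $x\in\cL$. The \emph{spectrum} of $\phi=\sum\hat\phi(x)e_x\in L^2(\T)$ is the support of $\hat\phi$. For $a\in C_c(\R^2)$ set
\[
E_{a,Q}=\sum_{x\in\Lambda}a(x/Q)\,e_x .
\]
Write $x'=\sigma_2x$ and $\g'=\sigma_2\g$. For $\g\in\G$ and $\xi,\eta\in\R^2$ define unitary operators by
\[
\g e_x=e_{\g x},\qquad\tau_\xi e_x=e(x\cdot\xi)e_x,\qquad\tau'_\eta e_x=e(x'\cdot\eta)e_x.
\]
The first is induced by an automorphism of $\T$ and the others by translations, so they all commute with taking absolute values. Moreover $\g\tau_\xi\g^{-1}=\tau_{\g^{-T}\xi}$. For a Schwartz function $\psi$ let
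\[
P_{\psi,r}=\int\hat\psi(\xi)\,\tau_{\xi/r}\,d\xi,\qquad\text{so that}\qquad P_{\psi,r}e_x=\psi(x/r)e_x.
\]
This is convolution with a measure of total variation at most $\|\hat\psi\|_1$.

\section{Counting results for discrete lattice orbits}\label{sec:count}

\begin{lm}\label{lm:ball}
Let $L\ge1$, $r>0$ and $x\in\R^2\setminus\{0\}$.
\begin{enumerate}
\item $\#\{\g\in\G_L:|\g x|\le r\}\ll Lr/|x|$, and likewise with $\g^{-1}x$, $\g^Tx$ or $\g^{-T}x$ in place of $\g x$. In particular $\#\G_L\ll L^2$.
\item If $g_1,g_2\in G$ satisfy $\|g_i\|\le L$ and $|g_i^{-1}x|\le r$, then $\|g_1^{-1}g_2\|\ll Lr/|x|$.
\item For finite $\cB\subset\G$, we have $\#\{(\g_1,\g_2)\in\G_L\times\G_L:\g_1^{-1}\g_2\in\cB\}\ll L^2(\#\cB)^{1/2}$.
\item For $\phi\in L^2(\T)$, we have $\|\sum_{\g\in\G_L}\g\phi\|_2\ll L\log(2L)\|\phi\|_2+L^2\|\phi\|_1$.
\end{enumerate}
\end{lm}

\begin{proof}
(1) If $\mathcal U$ is a small neighborhood of $I$, the sets $\mathcal U\g$ are disjoint. After a rotation, the count is therefore $\ll$ the volume of $\{(v\,|\,w)\in G:|v|\le2r/|x|,\ |w|\le2L\}$, which is $\ll\int_{|v|\le2r/|x|}L|v|^{-1}dv\ll Lr/|x|$. The variants follow since $\G_L$ is symmetric and $\g^{-T}$ is the conjugate of $\g$ by the rotation through $\pi/2$.

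(2) We may rotate $x$ to the first axis. The columns of $g_i^{-1}$ then have lengths at most $r/|x|$ and $L$. Each entry of $g_1^{-1}g_2=g_1^{-1}\operatorname{adj}(g_2^{-1})$ is a sum of two products of an entry of a first column with an entry of a second column, up to signs.

(3) Given $\beta\in\cB$, choose a unit vector $v$ with $|\beta v|=\|\beta\|$. If $\g_1\beta\in\G_L$ then $|\g_1\beta v|\le L$, which by (1) leaves $\ll L^2/\|\beta\|$ choices of $\g_1$. The $n$-th smallest norm of an element of $\G$ is $\gg\sqrt n$, so $\sum_{\beta\in\cB}\|\beta\|^{-1}\ll(\#\cB)^{1/2}$.

(4) The constant term of $\phi$ contributes $\ll L^2\|\phi\|_1$. By (1) and a dyadic decomposition, $\sum_{\g\in\G_L}|\g x|^{-1}\ll L\log(2L)|x|^{-1}$. Now apply Schur's test on $\ell^2(\cL\setminus\{0\})$ with the weight $|x|^{-1}$.
\end{proof}

The next lemma lets us discard the cusps.

\begin{lm}\label{lm:cusp}
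Fix $C\geq1$. Let $0<\eps<1$ and $1\le L\le Q$.
\begin{enumerate}
\item The number of $x\in\Lambda$ with $Q/C\le|x|\le CQ$ and $\ell(g_{Lx/Q})<\eps$ is $\ll\eps^2Q^2$.
\item The number of $\G$-classes of pairs $(x,y)\in\Lambda_1\times\Lambda_2$ such that $0<|x\wedge y|\le CQ^2$, and $|z\wedge x|,|z\wedge y|\le\eps Q$ for some $z\in Z$, is $\ll\eps^2Q^4$.
\end{enumerate}
\end{lm}

\begin{proof}
(1) For each such $x$ there is $z\in Z$ with $|z|\ll\eps L$ and $|z\wedge x|\le\eps Q/L$. By \eqref{phi}, the number of $x$ belonging to a given $z$ is
\[
\ll1+\sum_{0<|c|\le\eps Q/L}\varphi(c)\Big(1+\frac Q{|c||z|}\Big)\ll1+\frac{\eps^2Q^2}{L^2}+\frac{\eps Q^2}{L|z|}.
\]
Sum over $z$ using \eqref{equi}.

(2) We may take $z$ in a finite set of representatives of $\G\bk Z$. Put $c_1=z\wedge x$ and $c_2=z\wedge y$. They do not both vanish; say $c_1\ne0$. Modulo the stabilizer of $z$ there are $\varphi_1(c_1)$ choices of $x$, where $\varphi_i$ refers to $\G z$ and $\Lambda_i$. If $c_2=0$ there are at most two choices of $y$. Otherwise $y$ lies in one of $\varphi_2(c_2)$ progressions, along which $x\wedge y$ moves in steps of length $|c_1c_2|\le Q^2$. This leaves $\ll\varphi_2(c_2)Q^2/|c_1c_2|$ choices of $y$. Sum over $c_1,c_2$ using \eqref{phi}.
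\end{proof}

The mean value formula enters through the following bounds. The argument is that of \cite[Section 11]{BF}.

\begin{lm}\label{lm:pairs}
Fix $C\ge1$. Let $R\ge1$ and $\eps,r>0$.
\begin{enumerate}
\item The number of $(x,y)\in\Lambda_1\times\Lambda_2$ with $|x|\le CR$, $0<|y-x|\le C$ and $|x\wedge y|\le\eps R$ is $\ll1+\eps R^2$.
\item If $|a_x|\le1$, then $\int_{B_r}|\sum_{x\in\Lambda\cap B_{CR}}a_xe(x\cdot\xi)|^2d\xi\ll(1+r^2)R^2$.
\end{enumerate}
\end{lm}

\begin{proof}
(1) A parallel pair has $y=tx$ with $t\neq1$ in a fixed finite set, so there are $O(1)$ of them. Let $f$ be the indicator function of the open set $\{|x|<2CR,\ |y-x|<2C,\ 0<|x\wedge y|<2\eps R\}$. Whenever $\|g\|<2$, the number of remaining pairs is at most $\sum f(gx,gy)$. By \eqref{MVF} and \eqref{phi} it is
\[
\ll\sum_{0<|c|<2\eps R}\frac{\varphi(c)}{|c|}\int_{B_{2CR}}\frac{dx}{|x|}\ll\eps R^2.
\]
(2) Inserting a majorant of $B_1$ bounds the integral over $B_1$ by a constant times the number of pairs with $|x-y|\le1$, which is $\ll R^2$ by (1) and \eqref{equi}. Modulating the $a_x$ gives the same bound on every unit disk.
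\end{proof}

\section{Growth of Galois conjugates}\label{sec:Galois}

In this section $\sigma=\sigma_j$ and $\lambda=\lambda_j$ for some $j$. Since $\sigma$ takes parabolic elements to parabolic elements, there is a Lipschitz map $\mathfrak f:\h^2\to\h^2$ with $\mathfrak f(\g z)=\sigma(\g)\mathfrak f(z)$. Indeed, on a horoball at each cusp take an isometry, possibly orientation reversing, that conjugates the two parabolic generators, and extend over the compact part. Let $v_t$ be the point at time $t$ on the geodesic with initial unit vector $v$. Then $\operatorname{dist}(\mathfrak f(v_0),\mathfrak f(v_t))$ is a subadditive cocycle of size $O(t)$ over the geodesic flow of $\G\bk\h^2$. By Kingman's theorem and ergodicity,
\begin{equation}\label{King}
t^{-1}\operatorname{dist}(\mathfrak f(v_0),\mathfrak f(v_t))\to\lambda\qquad\text{for almost every }v.
\end{equation}
This limit is the normalized Lyapunov exponent because $\operatorname{dist}(i,gi)=2\log\|g\|$.

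\begin{lm}\label{lm:LLN}
Let $\eps>0$. As $L\to\infty$, all but $o(L^2)$ of the $\g\in\G_L$ satisfy $L^{\lambda-\eps}\le\|\sigma\g\|\le L^{\lambda+\eps}$, and all but $o(L^2)$ of the $x\in\Lambda\cap B_L$ satisfy $L^{\lambda-\eps}\le|\sigma x|\le L^{\lambda+\eps}$.
\end{lm}

\begin{proof}
We may assume $\|\g\|\ge L/\log L$. Let $z$ and $w$ be within distance $1$ of $i$ and $\g i$ respectively. Then $t=\operatorname{dist}(z,w)=2\log\|\g\|+O(1)$ and $\operatorname{dist}(\mathfrak f(z),\mathfrak f(w))=2\log\|\sigma\g\|+O(1)$. If $\g$ is exceptional, the ratio of these distances differs from $\lambda$ by at least $\eps/2$. The sets of pairs $(z,w)$ belonging to the various $\g$ have measure $\gg1$ and bounded overlap. By \eqref{King} and polar coordinates about $z$, the number of exceptional $\g$ is $\ll\int_{\log L}^{2\log L+2}o(1)\sinh t\,dt=o(L^2)$.

Let $\Lambda=\G x_0$. If $x=\beta x_0$, then $\beta x_0^*=x^*+tx$, and we can make $t$ bounded by multiplying $\beta$ by an element of the stabilizer of $x_0$. So every $x\in\Lambda\cap B_L$ equals $\g^{-1}x_0$ for some $\g\in\G_{CL}$, and the upper bound on $|\sigma x|$ follows. For the lower bound, let $\mathcal E$ be the set of $\g\in\G_{CL}$ with $\|\sigma\g\|\le L^{\lambda+\eps/2}$ and $|\sigma(\g^{-1}x_0)|\le L^{\lambda-\eps}$. By Lemma~\ref{lm:ball}(2), the elements $\beta$ of $\mathcal E^{-1}\mathcal E\subset\G_{C^2L^2}$ satisfy $\|\sigma\beta\|\ll L^{2\lambda-\eps/2}$, so there are $o(L^4)$ of them. Lemma~\ref{lm:ball}(3) gives $(\#\mathcal E)^2=o(L^4)$.
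\end{proof}

\begin{lm}\label{lm:LD}
There is $\kappa\in(0,1)$ such that $\#\{\g\in\G_L:\|\sigma\g\|\le T\}\ll TL^{2-\kappa}$ for all $L,T\ge1$.
\end{lm}

\begin{proof}
Let $\pi$ be the representation of $\G$ on $L^2(\R^2)$ through $\sigma$. The induced representation $\tilde\pi$ is the action of $G$ by right translation on maps $\Psi:G\to L^2(\R^2)$ with $\Psi(\g g)=\pi(\g)\Psi(g)$.

We first check that $\tilde\pi$ has no almost invariant vectors, following \cite[Section III.1]{Mar}. Suppose that unit vectors $\Psi_n$ are almost invariant. Then so are the functions $\|\Psi_n(\cdot)\|\in L^2(\G\bk G)$, and by the spectral gap of $\G\bk G$ they converge to a positive constant. Also $\iint_{\mathcal U\times\mathcal U}\|\Psi_n(g_1)-\Psi_n(g_2)\|^2\to0$ for each compact $\mathcal U\subset G$. Hence the averages $u_n$ of $\Psi_n$ over a fixed compact neighborhood of $I$ have norms tending to that constant, and $\pi(\g)u_n-u_n\to0$ for each $\g$. Projecting $|u_n|^2dx$ to the projective line and passing to a limit gives a nonzero finite $\sigma(\G)$-invariant measure. This is impossible, as $\sigma(\G)$ contains parabolic elements with distinct fixed points.

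By the description of the spherical unitary dual of $G$, there is thus $\kappa\in(0,1)$ with $\langle\tilde\pi(g)\Psi,\Psi\rangle\ll\|g\|^{-\kappa}\|\Psi\|^2$ for all $\mathrm{SO}(2)$-invariant $\Psi$. Take $\Psi(g)=\sum_{\|\g g\|\le2}\pi(\g)^{-1}\one_{B_1}$. Unfolding and using positivity,
\[
L^{2-\kappa}\gg\int_{\|g\|\le4L}\langle\tilde\pi(g)\Psi,\Psi\rangle\,dg\gg\sum_{\g\in\G_L}|B_1\cap\sigma(\g)^{-1}B_1|\gg\sum_{\g\in\G_L}\|\sigma\g\|^{-1}.\qedhere
\]
\end{proof}

\section{An uncertainty principle}\label{sec:UP}

In this section and the next, the only assumption on the exponents is that $\lambda:=\lambda_2<1$. We put $\kappa_0=\kappa(1-\lambda)/8$, with $\kappa$ given by Lemma~\ref{lm:LD} for $\sigma_2$.

For $\phi\in L^2(\T)$ define
\[
\cR_\phi(\xi)=\langle\tau_\xi|\phi|,|\phi|\rangle,\qquad A_r\phi=\frac1{|B_r|}\int_{B_r}\tau_\xi\phi\,d\xi,\qquad[\phi]_r=r\,\big\|A_r|\phi|\big\|_2.
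\]
Then $0\le\cR_\phi\le\|\phi\|_2^2$. The norm $[\,\cdot\,]_r$ is monotone in $|\phi|$ and invariant under translations of $\T$, so convolution with a measure increases it by a factor of at most the total variation. Since $r^2\one_{B_r}\ll\one_{B_r}*\one_{B_r}\ll r^2\one_{B_{2r}}$, and $B_s$ is covered by $O(s^2/r^2)$ translates of $B_r$ for $s\geq r$, we have
\begin{equation}\label{norm}
[\phi]_r^2\ll\int_{B_{2r}}\cR_\phi(\xi)\,d\xi,\qquad\int_{B_s}\langle\tau\tau_\xi|\phi|,|\phi|\rangle\,d\xi\ll\frac{s^2}{r^2}[\phi]_r^2
\end{equation}
for all $s\ge r$ and every translation $\tau$ of $\T$.

We call a set $X\subset\cL$ \emph{$(U,D)$-dispersing} if
\begin{equation}\label{disp}
\sum_{x\in X}|\hat\phi(x)|^2\le D^{-\kappa_0}\big(\|\phi\|_2^2+U^2[\phi]_{D/U}^2\big)\qquad\text{for all }\phi\in L^2(\T).
\end{equation}
To interpret this, suppose that along the orbits of $\tau_\xi$ the function $\phi$ consists of peaks of width $1/U$ at mutual distances at least $D/U$. Then $U[\phi]_{D/U}\asymp\|\phi\|_2$, and \eqref{disp} says that $\phi$ has little Fourier mass on $X$.

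\begin{prop}\label{prop:UP}
Fix $C\ge1$ and $\theta,\delta\in(0,1)$. For all large $U$, removing at most $\delta U^2$ points from $\Lambda\cap B_{CU}$ leaves a $(U,U^\theta)$-dispersing set.
\end{prop}

\begin{proof}
Put $D=U^\theta$, $N=D^{1/2}$, $J=N^{1+\lambda}$ and $Y=N^2/J=N^{1-\lambda}$. Let $\eps>0$ be small in terms of $\kappa_0$. The constants in exponents $O(\eps)$ below are absolute.

\emph{Step 1: the set $X$.} Let $\cB=\{\beta\in\G:\|\beta\|\le YN^{5\eps},\ \|\beta'\|\le N^{5\eps}\}$. By Lemma~\ref{lm:LD}, $\#\cB\ll N^{O(\eps)}Y^{2-\kappa}$. By \eqref{equi} and Lemma~\ref{lm:cusp}(1), all but $\delta U^2/2$ of the $x\in\Lambda\cap B_{CU}$ have $|x|\gg_\delta U$ and have $\g^{-1}g_{Nx/U}$ in a fixed compact set for some $\g\in\G$. For a constant $C_1=C_1(C,\delta)\geq1$, these $x$ satisfy
\[
|x|\ge U/C_1,\qquad x=\g u,\qquad u\in\Lambda\cap B_{C_1U/N},\qquad N/C_1^2\le\|\g\|\le C_1N.
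\]
Let $\cG$ be the set of $\g$ with norm in this range such that
\begin{equation}\label{good}
\|\g'\|\le N^{\lambda+\eps},\qquad\#(\G_{C_1N}\cap\g\cB)\le N^\eps(\#\cB)^{1/2}.
\end{equation}
By Lemma~\ref{lm:LLN}, Lemma~\ref{lm:ball}(3) and Markov's inequality, \eqref{good} excludes only $o(N^2)$ elements. Let $X$ consist of the $x$ that have a representation as above with
\[
\g\in\cG,\qquad|u'|\le U^\lambda N^{-\lambda+\eps},\qquad|x'|\ge U^\lambda N^{-\eps}.
\]
By Lemma~\ref{lm:LLN} these conditions remove $o(U^2)$ further points.

\emph{Step 2: a majorant.} Let $\psi$ be a majorant of $B_{C_1}$ and set
\[
m(p,q)=\sum_{\g\in\cG}\psi(N\g^{-1}p)\,\psi(N^{\lambda-\eps}\g'^{-1}q),\qquad p,q\in\R^2.
\]
Then $m\ge0$, and $m(x/U,x'/U^\lambda)\ge1$ for $x\in X$. Multiplying $\hat\phi(x)$ by
\[
\big(1-\zeta(2C_1x/U)\big)\big(1-\zeta(2N^\eps x'/U^\lambda)\big)
\]
does not change it on $X$, and amounts to convolution with a measure of bounded total variation. We may therefore assume that on the spectrum of $\phi$ the point $(p,q)=(x/U,x'/U^\lambda)$ satisfies
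\begin{equation}\label{region}
|p|\ge1/(2C_1),\qquad|q|\ge N^{-\eps}/2.
\end{equation}
Split $m=m_0+m_1$, where $\hat m_0(\xi,\eta)=\zeta(\xi/J)\hat m(\xi,\eta)$.

\emph{Step 3: the term $m_1$.} We have
\[
\hat m(\xi,\eta)=N^{-2-2\lambda+2\eps}\sum_{\g\in\cG}\hat\psi(N^{-1}\g^T\xi)\,\hat\psi(N^{\eps-\lambda}\g'^T\eta).
\]
This is supported in $B_D\times B_{N^{2\lambda}}$, and by Lemma~\ref{lm:ball}(1) the sum has $\ll N^2/|\xi|$ nonzero terms. Hence $|\hat m_1|\ll N^{-2\lambda+2\eps}/J$. By Fourier inversion and \eqref{norm},
\begin{align*}
\Big|\sum_xm_1\Big(\frac xU,\frac{x'}{U^\lambda}\Big)|\hat\phi(x)|^2\Big|&\le\iint|\hat m_1(\xi,\eta)|\,\big\langle\tau'_{\eta/U^\lambda}\tau_{\xi/U}|\phi|,|\phi|\big\rangle\,d\xi\,d\eta\\
&\ll\frac{N^{-2\lambda+2\eps}}J\,N^{4\lambda}\,U^2[\phi]^2_{D/U}=\frac{N^{2\eps}}Y\,U^2[\phi]^2_{D/U}.
\end{align*}

\emph{Step 4: the term $m_0$.} For $(p,q)$ as in \eqref{region} we bound
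\[
m_0(p,q)=\sum_{\g\in\cG}\psi(N^{\lambda-\eps}\g'^{-1}q)\int\hat\zeta(t)\,\psi\big(N\g^{-1}(p-t/J)\big)\,dt.
\]
Integrating first in the direction most expanded by $\g^{-1}$ shows that each term is $\ll J/(N\|\g\|)\ll1/Y$. By rapid decay, and since $J\le N^2$, a term is $O(N^{-10})$ unless
\[
|\g^{-1}p|\ll N^{1+\eps}/J\qquad\text{and}\qquad|\g'^{-1}q|\le N^{-\lambda+2\eps}.
\]
If $\g_1,\g_2\in\cG$ both satisfy these inequalities, Lemma~\ref{lm:ball}(2) and \eqref{region} give $\|\g_1^{-1}\g_2\|\ll YN^\eps$ and $\|(\g_1^{-1}\g_2)'\|\ll N^{4\eps}$. Thus $\g_2\in\g_1\cB$, and by \eqref{good} there are $\ll N^{O(\eps)}Y^{1-\kappa/2}$ such terms. So $|m_0(p,q)|\ll N^{O(\eps)}Y^{-\kappa/2}$.

Since $Y^{-1}\le Y^{-\kappa/2}=D^{-2\kappa_0}$, Steps 3 and 4 give \eqref{disp} for small $\eps$ and large $U$.
\end{proof}

\section{Exponential sums}\label{sec:flat}

The goal of this section is the orbit version of Theorem~\ref{thm:flatM}.

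\begin{thm}\label{thm:flat}
Suppose $\lambda_2<1$. For every $s>0$ and $a\in C_c(\R^2)$ there are functions $f_Q$ on $\T$ with $\|f_Q\|_\infty\le Q^{1+s}$ and $\|E_{a,Q}-f_Q\|_2=o(Q)$ as $Q\to\infty$.
\end{thm}

\subsection{Passing between scales}

By Lemma~\ref{lm:ball}(1), if $|x|\gg LU$ then
\begin{equation}\label{overlap}
\#\{\g\in\G_{CL}:|\g^{-1}x|\le2CU\}\ll1.
\end{equation}

\begin{lm}\label{lm:factor}
Given $a\in C_c(\R^2)$ and $\delta>0$, there are a real $\chi\in C_c^\infty(\R^2\setminus\{0\})$ and finitely many $\alpha_i\in C_c(\mathrm M_2(\R))$, $b_i\in C_c(\R^2)$ such that for all $L,U\ge1$,
\[
\Big\|E_{a,LU}-\sum_iP_{\chi,LU}\sum_{\g\in\G}\alpha_i(\g/L)\,\g E_{b_i,U}\Big\|_2\le\delta LU.
\]
\end{lm}

\begin{proof}
Put $Q=LU$. By \eqref{equi} we may assume that $a$ vanishes near $0$. Choose $0\le\chi\le1$ equal to $1$ on the support of $a$. Extend $\rho_\eps$ continuously to $\mathrm M_2(\R)$, and consider the continuous function
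\[
W(A,v)=a(Av)\,\rho_\eps\big(v\,\big|\,\operatorname{adj}(A)(Av)^*\big),\qquad A\in\mathrm M_2(\R),\ v\in\R^2.
\]
For $x=\g u$ we have $W(\g/L,u/U)=a(x/Q)\rho_\eps(\g^{-1}g_{Lx/Q})$. When this is nonzero, $\|\g/L\|$ and $|u/U|$ are bounded in terms of $a$ and $\eps$. So we may cut $W$ off to have compact support without changing these values. By \eqref{rho} and Lemma~\ref{lm:cusp}(1),
\[
\Big\|E_{a,Q}-P_{\chi,Q}\sum_{\g\in\G,\,u\in\Lambda}W(\g/L,u/U)\,e_{\g u}\Big\|_2\ll\eps Q.
\]
Fix $\eps$ small. Approximate $W$ uniformly to within $\eps_1$ by a finite sum $\sum\alpha_i(A)b_i(v)$, with supports bounded independently of $\eps_1$. By \eqref{overlap}, this changes $O(Q^2)$ Fourier coefficients by $O_\eps(\eps_1)$ each. Take $\eps_1$ small.
\end{proof}

\subsection{The inductive step}

\begin{prop}\label{prop:step}
Fix $\eps\in(0,1)$, $C\ge1$ and a real $\chi\in C_c^\infty(\R^2\setminus\{0\})$. Let $L$ be large, $U\ge1$ and $D=L^{\eps/3}$, and let $X$ be $(U,D)$-dispersing. Suppose that $f$ has spectrum in $\cL\cap B_{CU}$, with $\|f\|_2\le V$ and $\|f\|_\infty\le H$, where $H\ge LV$. Let $|\alpha_\g|\le1$ and
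\[
F=P_{\chi,LU}\sum_{\g\in\G_{CL}}\alpha_\g\,\g f,\qquad\Delta^2=\sum_{x\notin X}|\hat f(x)|^2.
\]
Then
\[
\big\|F\,\one_{\{|F|>L^{1+\eps}H\}}\big\|_2\ll L\big(\Delta+D^{-\kappa_0/36}V\big).
\]
\end{prop}

\begin{proof}
Normalize $H=1$, so that $V\le1/L$. Write $\Pi=P_{\chi,LU}$ and $t=D^{\kappa_0/9}$. All sums over $\g$ run over $\G_{CL}$. Put
\[
h=F\,\one_{\{|F|>L^{1+\eps}\}},\qquad h_\g=P_{\zeta,CU}\,\g^{-1}\Pi h.
\]
Since $P_{\zeta,CU}f=f$, and by Parseval's identity and \eqref{overlap},
\begin{equation}\label{dual}
\|h\|_2^2=\langle F,h\rangle=\sum_\g\alpha_\g\langle f,h_\g\rangle,\qquad\sum_\g\|h_\g\|_2^2\ll\|h\|_2^2.
\end{equation}
In particular $\|h\|_2\ll LV$.

\emph{Step 1: $h$ is sparse.} Let $\psi$ be a majorant of $B_1$ and $\tilde A=\int\psi(\xi)\tau_{L\xi/U}\,d\xi$. This operator dominates $A_{L/U}$ on nonnegative functions, and annihilates $e_x$ when $|x|>U/L$. Let $F_\g=\Pi\g f$. If $\tilde A(F_{\g_1}\overline{F_{\g_2}})\ne0$, there are $x_i$ in the spectrum of $F_{\g_i}$ with $|x_1-x_2|\le U/L$. Then $|x_1|\gg LU$ and $|\g_1^{-1}x_1|,|\g_2^{-1}x_1|\le2CU$, so $\|\g_1^{-1}\g_2\|\ll1$ by Lemma~\ref{lm:ball}(2). Each $\g_1$ thus interacts with $O(1)$ elements $\g_2$, and $\tilde A|F|^2\ll\tilde A\sum_\g|F_\g|^2$ pointwise.

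If $\Pi$ is convolution with $\nu$, then $|F_\g|^2\ll|\nu|*\g|f|^2$ by Cauchy--Schwarz. We apply Lemma~\ref{lm:ball}(4) to $|f|^2$, whose $L^2$ norm is at most $V$ and whose $L^1$ norm is at most $V^2\le V/L$. This gives $\|A_{L/U}|F|^2\|_2\ll LV\log L$. As $|h|\le L^{-1-\eps}|F|^2$,
\begin{equation}\label{sparse}
U^2[\Pi h]^2_{L/U}\ll U^2[h]^2_{L/U}\ll L^{-2\eps}(LV\log L)^2\ll D^{-5}L^2V^2.
\end{equation}

\emph{Step 2: the $h_\g$ have small autocorrelations.} For $0<|\xi|\le2D$, call $\g$ \emph{transverse to $\xi$} if $|\g^{-T}\xi|\ge2CtL$. By Lemma~\ref{lm:ball}(1), all but $O(tL^2/|\xi|)$ elements are transverse. We claim that
\begin{equation}\label{trans}
\sum_{\g\text{ transverse to }\xi}\cR_{h_\g}(\xi/U)\ll D^{-2}L^2V^2.
\end{equation}
We have $|h_\g|\le\int|\hat\zeta(\eta)|\,\tau_{\eta/(CU)}\g^{-1}|\Pi h|\,d\eta$. Hence
\[
\cR_{h_\g}(\xi/U)\le\int\omega(\eta)\,\cR_{\Pi h}\big(\g^{-T}(\xi+\eta)/U\big)\,d\eta
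\]
for a fixed bounded, rapidly decreasing function $\omega$. Since $t$ is a fixed power of $L$, the range $|\eta|>t$ contributes $O(L^{-10}\|h\|_2^2)$, which is negligible. For $|\eta|\le t$ substitute $z=\g^{-T}(\xi+\eta)$. If $\g$ is transverse then $L\le|z|\le3CDL$, and $|\g^Tz|\le3D$. By Lemma~\ref{lm:ball}(1), each such $z$ arises from $O(D)$ elements $\g$. By \eqref{norm} the total contribution is
\[
\ll D\int_{|z|\le3CDL}\cR_{\Pi h}(z/U)\,dz\ll D^3U^2[\Pi h]^2_{L/U},
\]
and \eqref{trans} follows from \eqref{sparse}.

\emph{Step 3: the part of $f$ that meets many $h_\g$ has isolated peaks.} Set
\[
v_\g=\min(|h_\g|,|f|),\qquad\Omega=\Big\{\sum_\g v_\g\ge t^{-1}L^2|f|\Big\},\qquad\phi=f\one_\Omega.
\]
Then $|\phi|\le tL^{-2}\sum_\g v_\g\one_\Omega$. The triangle inequality, Cauchy--Schwarz and \eqref{norm} give
\[
U^2[\phi]^2_{D/U}\ll\frac{t^2}{L^2}\int_{|\xi|\le2D}\sum_\g\cR_{v_\g\one_\Omega}(\xi/U)\,d\xi.
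\]
For transverse $\g$ we use $v_\g\le|h_\g|$ and \eqref{trans}. For the others we use $v_\g\one_\Omega\le|\phi|$. Thus
\[
U^2[\phi]^2_{D/U}\ll t^2V^2+t^3\int_{|\xi|\le2D}\cR_\phi(\xi/U)\,\frac{d\xi}{|\xi|}.
\]
In the last term the range $|\xi|\le t^4$ contributes $\ll t^7V^2$. By \eqref{norm} the rest contributes $\ll t^{-1}U^2[\phi]^2_{D/U}$, which is absorbed by the left side for large $L$. Therefore $U^2[\phi]^2_{D/U}\ll t^7V^2$.

Since $X$ is dispersing, $\sum_{x\in X}|\hat\phi(x)|^2\ll t^{-2}V^2$. Hence $\|\phi\|_2^2=\langle f,\phi\rangle\ll t^{-1}V^2+\Delta\|\phi\|_2$, that is,
\begin{equation}\label{small}
\|\phi\|_2\ll\Delta+t^{-1/2}V.
\end{equation}

\emph{Step 4: conclusion.} By \eqref{dual}, $\|h\|_2^2\le\sum_\g\int|f||h_\g|$, and the integrals over $\Omega$ contribute $\ll L\|\phi\|_2\|h\|_2$. Outside $\Omega$ we have $\sum_\g v_\g^2\le t^{-1}L^2|f|^2$. Since $|f||h_\g|\le v_\g(|f|+|h_\g|)$, Cauchy--Schwarz bounds the remaining contribution by $O(t^{-1/2}L^2V^2)$. With \eqref{small} we obtain $\|h\|_2\ll L(\Delta+t^{-1/4}V)$.
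\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flat}]
The statement is trivial for $s=2$. It suffices to show that if it holds for some $s\in(0,2]$ and all test functions, then it holds for $s-s^2/8$, because the iterates of this map tend to $0$.

Write $Q=LU$ with $L=U^{s/2}$, and take $\eps=s/4$, so that $D=L^{\eps/3}=U^{s^2/24}$. Fix $\delta>0$, and consider one of the terms $TE_{b,U}$ in Lemma~\ref{lm:factor}, where $T=P_{\chi,Q}\sum_\g\alpha(\g/L)\g$. We may assume $|\alpha|\le1$. Choose $C\geq1$ so that $\alpha$ is supported on matrices of norm at most $C$, and $b$ is supported in $B_{C/2}$. Applying $P_{\zeta,CU/2}$ to the approximant of $E_{b,U}$ given by the hypothesis, we get $f$ with spectrum in $B_{CU}$ and
\[
\|f\|_\infty\ll U^{1+s},\qquad\|f\|_2\ll U,\qquad\|E_{b,U}-f\|_2=o(U).
\]
By \eqref{overlap}, $T$ has norm $\ll L$ on functions with spectrum in $B_{CU}$. So $F=Tf$ satisfies $\|TE_{b,U}-F\|_2=o(Q)$.

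For each $\delta_1>0$ and large $U$, Proposition~\ref{prop:UP} provides a $(U,D)$-dispersing set for which $\Delta\le\delta_1U$. Apply Proposition~\ref{prop:step} with $V\asymp U$ and $H\asymp U^{1+s}$. It shows that $F$ is within $o(Q)$ in $L^2$ of a function bounded by
\[
L^{1+\eps}H\ll Q^{1+s}L^{-3s/4}\le Q^{1+s-3s^2/16}.
\]
Summing the finitely many terms, we find that for large $Q$ the $L^2$ distance from $E_{a,Q}$ to the set of functions bounded by $Q^{1+s-s^2/8}$ is at most $2\delta Q$. As $\delta$ is arbitrary, this distance is $o(Q)$.
\end{proof}

\section{Equidistribution of differences}\label{sec:diff}

\begin{prop}\label{prop:diff}
Suppose $\lambda_2+\dots+\lambda_d<1$. Let $\Phi(g)=\sum_{\g\in\G}\phi(\g g)$ with $\phi\in C_c^\infty(G)$, and let $\langle\Phi\rangle$ be its mean over $\G\bk G$. If $W\in C_c(\R^2\times\R^2)$ vanishes near the diagonal, then
\[
\lim_{Q\to\infty}\frac1{Q^4}\sum_{x\in\Lambda_1,\,y\in\Lambda_2}W\Big(\frac xQ,\frac yQ\Big)\Phi(g_{y-x})=c_{\Lambda_1}c_{\Lambda_2}\langle\Phi\rangle\iint W.
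\]
\end{prop}

\begin{proof}
By uniform approximation we may take $W(p,q)=a(p)b(q)$, where $a,b$ are real and have disjoint supports. Choose $\omega\in C_c^\infty(\R^2\setminus\{0\})$ equal to $1$ on $\operatorname{supp}b-\operatorname{supp}a$, and put $k(w)=\omega(w/Q)\Phi(g_w)$. The sum to be evaluated is
\[
\Sigma(k):=\sum_{x,y}a(x/Q)b(y/Q)k(y-x)=\int_{\R^2}\hat k(\xi)\,\overline{S_a(\xi)}\,S_b(\xi)\,d\xi,
\]
where $S_a(\xi)=\sum_{x\in\Lambda_1}a(x/Q)e(x\cdot\xi)$, and $S_b$ is defined likewise with $\Lambda_2$.

We first bound $\hat k$. For a suitable $C$ we have $k(w)=\sum_{\g\in\G_{CQ}}\phi_\g(\g w)$, where
\[
\phi_\g(v)=\omega(\g^{-1}v/Q)\,\phi\big(v\,\big|\,(\g/Q)(\g^{-1}v/Q)^*\big).
\]
The matrices $\g^{\pm1}/Q$ are bounded, so the $\phi_\g$ are supported in a fixed disk and have uniformly bounded derivatives of each order. Now $\hat k(\xi)=\sum_\g\hat\phi_\g(\g^{-T}\xi)$. We always have $|\g^{-T}\xi|\gg|\xi|/Q$, and by Lemma~\ref{lm:ball}(1) there are $\ll Qr/|\xi|$ elements with $|\g^{-T}\xi|\le r$. Summing dyadically gives, for every $n$,
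\begin{equation}\label{khat}
|\hat k(\xi)|\ll_n\min\Big(Q^2,\frac Q{|\xi|}\Big)\Big(1+\frac{|\xi|}Q\Big)^{-n}.
\end{equation}
Fix a large $J$, and write $k=k_0+k_1+k_2$ with
\[
\hat k_0(\xi)=\zeta(Q\xi/J)\,\hat k(\xi),\qquad\hat k_2(\xi)=\big(1-\zeta(J\xi/Q)\big)\hat k(\xi).
\]
We let $Q\to\infty$ and then $J\to\infty$.

\emph{Low frequencies.} The matrix $g_{Qw}$ is the rotation through the argument of $w$, multiplied on the right by $\operatorname{diag}(Q|w|,(Q|w|)^{-1})$. Expanding circular arcs equidistribute in $\G\bk G$, by mixing \cite{EM}. Therefore $Q^{-2}\hat k(\eta/Q)\to\langle\Phi\rangle\hat\omega(\eta)$ for each $\eta$. By \eqref{equi} and dominated convergence,
\[
Q^{-4}\Sigma(k_0)\to c_{\Lambda_1}c_{\Lambda_2}\langle\Phi\rangle\int\zeta(\eta/J)\,\hat\omega(\eta)\hat a(\eta)\hat b(-\eta)\,d\eta.
\]
As $J\to\infty$ the integral tends to $\iint a(p)b(q)\omega(q-p)\,dp\,dq=\iint W$.

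\emph{Intermediate frequencies.} The function $\hat k_1$ is supported in $J/Q\le|\xi|\le2Q/J$. By \eqref{khat}, Cauchy--Schwarz and Lemma~\ref{lm:pairs}(2), summing over dyadic $r$ in this range,
\[
|\Sigma(k_1)|\ll\sum_r\frac Qr(1+r^2)Q^2\ll\frac{Q^4}J.
\]

\emph{High frequencies.} It remains to show that $\Sigma(k_2)=o(Q^4)$ for fixed $J$. Constants may now depend on $J$. The function $k-k_2$ is a smoothing of $k$ at scale $J/Q$. This and \eqref{khat} give
\begin{equation}\label{k2}
|k_2(w)|\ll_n(1+|w|/Q)^{-n},\qquad|\hat k_2(\xi)|\ll_n(1+|\xi|/Q)^{-n}.
\end{equation}
By hypothesis we can choose $\eps,\nu>0$ so that the numbers $T_j=Q^{\lambda_j+\eps}$, $2\le j\le d$, have product $T=Q^{1-\nu}$. Let $E_1$ and $E_2$ be the sums $E_{a,Q}$ over $\Lambda_1$ and $E_{b,Q}$ over $\Lambda_2$, restricted to the vectors with $|\sigma_jx|\le T_j$ for all $j\ge2$. By Lemma~\ref{lm:LLN} this omits $o(Q^2)$ vectors. Since $k_2$ is bounded,
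\begin{equation}\label{torus}
\Sigma(k_2)=\langle\cK E_1,E_2\rangle+o(Q^4),\qquad\cK=\sum_{w\in\cL}k_2(w)\prod_{j\ge2}\zeta\Big(\frac{\sigma_jw}{2T_j}\Big)\,e_w.
\end{equation}

The map $(\sigma_1,\dots,\sigma_d)$ embeds $\cL$ as a lattice in $(\R^2)^d$. Through the trace form, the dual lattice is also the image of a finitely generated subgroup of $\K^2$. Nonzero elements of either group satisfy $\prod_j|\sigma_jw|\gg1$, as one sees by taking the norm of a nonzero coordinate. So a product of disks of radii $r_1,\dots,r_d$, with any centers, contains at most one point of either lattice if $r_1\cdots r_d$ is small. In general, subdividing the first disk, it contains $\ll1+(r_1\cdots r_d)^2$ points. Combining this with \eqref{k2}, Parseval's identity and Poisson summation give respectively
\[
\|\cK\|_2\ll QT=Q^{2-\nu},\qquad\|\cK\|_\infty\ll T^2\big(1+Q^2/T^2\big)\ll Q^2.
\]
By Theorem~\ref{thm:flat} there is $f$ with $\|f\|_\infty\le Q^{1+\nu/2}$ and $\|E_1-f\|_2=o(Q)$. Hence
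\[
\|\cK E_1\|_2\le\|\cK\|_2\|f\|_\infty+\|\cK\|_\infty\|E_1-f\|_2=o(Q^3).
\]
As $\|E_2\|_2\ll Q$, \eqref{torus} gives $\Sigma(k_2)=o(Q^4)$.
\end{proof}

\section{Pair correlations}\label{sec:proofs}

\subsection{Discrete lattice orbits}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Replacing $f(v,w)$ by $f(gv,gw)$, we may take $g=I$. By positivity it is enough to treat continuous $f$. Let $N_R(f)$ be the sum in the theorem. By Lemma~\ref{lm:pairs}(1), the region $|v\wedge w|\le\eps$ contributes $O(1+\eps R^2)$. So we may assume that $f$ is supported in $\{v\wedge w\ne0\}$. There we use the coordinates
\[
s=w\wedge v\in\R\setminus\{0\},\qquad g=(w\,|\,v/s)\in G,\qquad dv\,dw=|s|\,ds\,dg.
\]
Since $N_R(f)\ll\|f\|_\infty R^2$ for $f$ supported in a fixed compact set, we may further assume $f=\chi(s)\phi(g)$ with $\chi\in C_c(\R\setminus\{0\})$ and $\phi\in C_c^\infty(G)$. Let $\Phi(g)=\sum_\g\phi(\g g)$ and $Q=\sqrt R$.

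To a linearly independent pair $(x,y)$, with $w=y-x$, attach
\[
s=\frac{y\wedge x}{Q^2},\qquad g=\Big(w\,\Big|\,\frac x{sQ^2}\Big),\qquad\tilde g=\Big(\frac wQ\,\Big|\,\frac x{sQ}\Big).
\]
The group $\G$ acts freely on such pairs, fixing $s$ and multiplying $g,\tilde g\in G$ on the left. Thus $N_R(f)$ is the sum of $\chi(s)\Phi(g)$ over $\G$-classes of pairs.

If $\chi(s)\ne0$ and $\ell(\tilde g)<\eps$, then some $z\in Z$ has $|z\wedge x|,|z\wedge y|\ll\eps Q$. By Lemma~\ref{lm:cusp}(2) this happens for $O(\eps^2R^2)$ classes. Inserting the factor $\sum_\g\rho_\eps(\g\tilde g)$ from \eqref{rho} and unfolding, we get
\[
N_R(f)=\sum_{x\in\Lambda_1,\,y\in\Lambda_2}\chi(s)\rho_\eps(\tilde g)\Phi(g)+O(\eps^2R^2).
\]
Here $\chi(s)\rho_\eps(\tilde g)=W(x/Q,y/Q)$ for a function $W\in C_c(\R^2\times\R^2)$ that is independent of $Q$ and vanishes near the diagonal, and $\iint W=\int|s|\chi(s)\,ds\int_G\rho_\eps$. On its support $|w|\asymp Q$ and $|x|\ll Q$, so the second column of $g$ is $w^*+tw$ with $t=O_\eps(Q^{-2})$. By uniform continuity $\Phi(g)=\Phi(g_w)+o(1)$. Proposition~\ref{prop:diff} now gives
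\[
R^{-2}N_R(f)=c_{\Lambda_1}c_{\Lambda_2}\langle\Phi\rangle\int|s|\chi(s)\,ds\int_G\rho_\eps+O(\eps^2)+o(1).
\]
As $\eps\to0$, $\langle\Phi\rangle\int_G\rho_\eps\to\langle\Phi\rangle\operatorname{vol}(\G\bk G)=\int_G\phi$. So the limit is $c_{\Lambda_1}c_{\Lambda_2}\iint f$.
\end{proof}

\subsection{Veech surfaces}

Let $M$ be a nonarithmetic Veech surface with trace field $\K$, and let $\G=\pm\G_M$. We use the following facts, for which see also \cite[Section 2]{AD}. The field $\K$ is totally real of degree $d\geq2$ \cite{GJ,HL}. After a linear change of coordinates, the absolute periods lie in $\K^2$ and $\G\subset\SL_2(\K)$ \cite{GJ,KS}. The Galois conjugates of the tautological plane form a direct sum of flat subbundles of the Hodge bundle, with monodromies $\sigma_1,\dots,\sigma_d$ \cite{Mol}. Hence $\lambda_1,\dots,\lambda_d$ occur, with multiplicity, among the Kontsevich--Zorich exponents. The top exponent is simple for every ergodic invariant probability measure \cite{For}, so $\lambda_j<1$ for $j\ge2$.

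The relative periods also lie in $\K^2$. Indeed, take an affine automorphism with hyperbolic derivative $A$ that fixes every singular point. If $x$ is the holonomy of a saddle connection, then $(A-I)x$ is an absolute period, and $A-I\in\GL_2(\K)$. So the $\mathcal O_\K$-module $\cL$ generated by the relative periods satisfies (A) and contains $S_M$. Write $S_M$ as a finite disjoint union of discrete orbits $\Lambda_i$, so that $c_M=\sum c_{\Lambda_i}$.

\begin{proof}[Proof of Theorem~\ref{thm:pc}]
The displayed limit is invariant under linear changes of coordinates. It follows by summing Theorem~\ref{thm:main}, with $f=\one_{\Omega\times B}$, over all pairs $\Lambda_i,\Lambda_j$. Taking $\Omega=B_1$ and $B=B_{s/\sqrt{c_M}}$ gives $R_2(B_s,S_M,R)\to\pi s^2$. When $d=2$ the hypothesis is $\lambda_2<1$, which always holds.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Each genus contains only finitely many Teichm\"uller curves with $d>2$, by Eskin, Filip and Wright \cite{EFW}. Since $d$ is at most the genus, there are none in genus two. In the listed strata of genus three, Chen and M\"oller \cite{CM} showed that the sum of the nonnegative exponents of every Teichm\"uller curve is one of $\frac95,\frac85,\frac74,\frac53,\frac{11}6$. So $\lambda_2+\dots+\lambda_d\le\frac56$ there. Apply Theorem~\ref{thm:pc}.
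\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flatM}]
Restriction of characters maps $\T$ onto the dual of the group generated by $S_M$ and preserves Haar measure, so we may work on $\T$. By \eqref{equi}, the sharp cutoff in $E_R$ can be replaced by a continuous one with an $L^2$ error of at most $\delta R$, for any $\delta>0$ and large $R$. Applying Theorem~\ref{thm:flat} to each $\Lambda_i$ gives $f_R$ with $\|f_R\|_\infty\ll R^{1+\eps/2}$ and $\|E_R-f_R\|_2=o(R)$. For large $R$ we have $|E_R|\le2|E_R-f_R|$ wherever $|E_R|>R^{1+\eps}$, and the theorem follows.
\end{proof}

\end{document}
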